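\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,bm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ba}{\bm{a}}
\newcommand{\bb}{\bm{b}}
\newcommand{\bt}{\bm{t}}
\newcommand{\bu}{\bm{u}}
\newcommand{\bw}{\bm{w}}
\newcommand{\bx}{\bm{x}}
\newcommand{\by}{\bm{y}}
\newcommand{\bz}{\bm{z}}
\DeclareMathOperator{\rank}{rank}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

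\title{Wooley's conjecture on the density of zeros of cubic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Wooley's conjecture that an integral cubic form in $n\ge 10$ variables has $\gg B^{n-9}$ integer zeros of size at most $B$. More generally, for $n\ge 8$, a geometrically integral cubic hypersurface in $\PP^{n-1}$ that has a rational point and is not a cone has $\gg B^{n-7}$ rational points of height at most $B$ in each nonempty Zariski open subset. The points are found on a quadric when the hypersurface contains a large rational linear space, and on a tangent hyperplane section otherwise. The second case rests on a construction of many nearly well-rounded lattices on which a quadratic form and a cubic form are both divisible by a large square.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In a survey published in 1999, Wooley \cite{Woo} proposed a lower bound for the number of zeros of a completely arbitrary cubic form. For a nonzero cubic form $F\in\ZZ[x_1,\dots,x_n]$, put
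\[
N_F(B):=\#\{\bx\in\ZZ^n: |\bx|\le B,\ F(\bx)=0\},
\]
where $|\bx|=\max_i|x_i|$.

\begin{conjecture}[Wooley]\label{conj}
If $n\ge 10$, then $N_F(B)\gg_F B^{n-9}$.
\end{conjecture}

The exponent cannot be increased. A classical construction with norm forms gives a cubic form in nine variables with no nontrivial rational zero. When this is regarded as a form in $n$ variables, its rational zeros make up a vector space of dimension $n-9$.

Previous work is conveniently described in terms of the invariant $h(F)$, the least codimension of a subspace of $\QQ^n$ on which $F$ vanishes. Trivially $N_F(B)\gg B^{n-h(F)}$. Davenport and Lewis \cite{DL} used the circle method to obtain $N_F(B)\gg B^{n-3}$ when $h(F)\ge 17$, and Bernert \cite{Ber}, building on Heath-Brown \cite{HB}, extended this to $h(F)\ge 14$. Hence $N_F(B)\gg B^{n-13}$ in all cases. Kumaraswamy and Rome \cite[Theorem~1.5]{KR} proved Conjecture~\ref{conj} for forms in $n\ge 39$ variables that do not define a cone. The case $n=10$ is equivalent to the Artin--Davenport conjecture that every cubic form in ten variables has a nontrivial rational zero, which was recently proved by Bonolis, Browning, Glas and Wang \cite[Theorem~1.1]{BBGW}. We settle the remaining cases.

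\begin{thm}\label{thm:wooley}
Conjecture~\ref{conj} holds for every $n\ge 10$.
\end{thm}

Let $X\subset\PP^{n-1}$ be the hypersurface $F=0$. For a Zariski open subset $U\subset X$, let $N(U,B)$ be the number of rational points on $U$ of naive height at most $B$. If $X$ has a rational point and mild singularities, then the conjectures of Batyrev and Manin \cite{BM} predict that $N(U,B)=B^{n-3+o(1)}$ for all sufficiently small nonempty $U$. The circle method gives the expected lower bound for nonsingular $X$ with $n\ge 9$, by work of Hooley \cite{Hoo}. For non-conical $X$ with arbitrary singularities, Kumaraswamy and Rome \cite[Theorem~2.7]{KR} show that $N(X,B)\gg B^{n-7-\delta}$ once $n\gg\delta^{-1}$, provided that $X$ lies outside an explicit family. They obtain larger exponents for certain special classes of forms.

Theorem~\ref{thm:wooley} will be deduced from the following result, which has no exceptional family and applies to every open subset.

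\begin{thm}\label{thm:open}
Let $n\ge 8$ and let $X\subset\PP^{n-1}$ be a geometrically integral cubic hypersurface over $\QQ$. Suppose that $X$ is not a cone and that $X(\QQ)\ne\emptyset$. Then for every nonempty Zariski open subset $U\subset X$ and every $\ve>0$, we have
\[
N(U,B)\gg_{U,\ve}B^{n-7+\delta_n-\ve},
\qquad\text{where }\delta_n:=\min\Bigl\{1,\frac{15}{n+1}\Bigr\},
\]
as $B\to\infty$. In particular, $N(U,B)\gg_U B^{n-7}$.
\end{thm}

Thus cones over hypersurfaces without rational points are the only cubics whose exponent can be less than $n-7$.

\begin{cor}\label{cor}
Let $n\ge 10$ and let $X\subset\PP^{n-1}$ be any cubic hypersurface over $\QQ$. Then either $N(X,B)\gg B^{n-7}$, or $X$ is a cone whose rational points all lie in its vertex. In the second case the rational zeros of $F$ form a vector space of dimension at least $n-9$.
\end{cor}

In \cite[Conjecture~1.4]{KR}, Wooley's conjecture is stated for $N(X,B)$ in place of $N_F(B)$. Corollary~\ref{cor} proves that version too, apart from one degenerate case in which it visibly fails: if $n=10$ and $X$ is a cone over a cubic in $\PP^8$ with no rational points, then $X(\QQ)$ is a single point.

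\subsection*{Overview of the paper}

The proof of Theorem~\ref{thm:open} does not use the circle method. If $h(F)\le 5$, then projection from a large linear space fibres $X$ into quadrics, as in the work of Watson \cite{Wat} and in \cite{KR}. A single fibre contains enough points.

Suppose that $h(F)\ge 6$. The tangent hyperplane at a general rational point cuts out a cubic with a double point. Apart from variables that do not occur, its equation is
\[
x_0Q(\bz)+C(\bz)=0,\qquad \bz=(z_1,\dots,z_m),\quad m\le n-2,
\]
with $Q$ quadratic and $C$ cubic. The classical parametrisation $\bz\mapsto(-C(\bz),Q(\bz)\bz)$, used naively, gives only about $B^{m/3}$ points. We do better by arranging for $Q(\bz)$ and $C(\bz)$ to have a common factor $q^2$ that is almost as large as $Q(\bz)$ itself.

Let $V$ be the variety $Q=C=0$. Each of the roughly $q^{m-3}$ smooth points of $V$ modulo $q$ determines a lattice of determinant $q^{m+1}$ on which $Q$ and $C$ are divisible by $q^2$. Lattices of this kind are used for upper bounds by Browning and Heath-Brown \cite{BHB}, and their archimedean analogues appear in the work of Elkies \cite{Elk} and Beresnevich \cite{Bere} on rational points near manifolds. If such a lattice has a basis of vectors of size about $q^{1+1/m}$, then it yields a rational point of height at most about $q^{1+3/m}$. Summing over $q$ leads to the exponent
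\begin{equation}\label{eq:exponent}
\frac{m-2}{1+3/m}=m-5+\frac{15}{m+3}.
\end{equation}

Minkowski's first theorem is not enough here, since the short vector it provides could share a factor with $q$ or be a zero of $Q$. We therefore take $q$ to be a product of many primes and impose the congruences one prime at a time. At each stage at most $m-1$ subspaces threaten to unbalance the lattice, and most points of $V$ modulo the next prime are in general position with respect to them. This is carried out in \S\ref{sec:lattices}. It is an arithmetic version of the non-divergence arguments of Eskin, Margulis and Mozes \cite{EMM} and of Kleinbock and Margulis \cite{KM}.

For general position we need $V$ to be geometrically integral, not contained in a hyperplane, and not a cone. In \S\ref{sec:geometry} we obtain this from the absence of large rational linear spaces on $X$, using a tangent space lemma for the Hessian that goes back to Davenport. The points are counted in \S\ref{sec:count}. The theorem on ten variables from \cite{BBGW} enters only in the proof of Corollary~\ref{cor}.

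\subsection*{Final remarks}

Theorem~\ref{thm:open} does not reach the exponent $n-3$ predicted by Batyrev and Manin. For large $n$ we lose one power of $B$ by working in a hyperplane, one by using only square moduli, and two because the vectors $\bz$ have size $q^{1+1/m}$ rather than $q$.

\section{Technical lemmas}

\subsection{Conventions}

Implied constants may depend on the forms under discussion and on $\ve$, and $B$ is always sufficiently large. For rational forms $G$ and $\Psi$ in the same variables, let $N(G,\Psi;B)$ be the number of rational points of projective space of height at most $B$ at which $G=0$ and $\Psi\ne0$. An injective $\QQ$-linear map changes heights by a bounded factor. Hence our lower bounds are unaffected by rational changes of variables, and they pass from a subspace to the ambient space. We write $\partial_{\bu}G=\bu\cdot\nabla G$.

We make repeated use of the Schwartz--Zippel bound.

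\begin{lemma}\label{lem:SZ}
Let $S$ be a set of $A$ elements of a field. A nonzero polynomial of degree at most $D$ in $m$ variables over that field has at most $DA^{m-1}$ zeros in $S^m$.
\end{lemma}

\subsection{Points on quadrics}

The following crude estimate is well known, but it is quicker to prove it than to extract it from the literature for all ranks.

\begin{lemma}\label{lem:quadric}
Let $f$ be a rational quadratic form in $s\ge 4$ variables and let $\Psi$ be a rational form in the same variables. Suppose that $\ba\in\QQ^s$ satisfies $f(\ba)=0$, $\nabla f(\ba)\ne\bm0$ and $\Psi(\ba)\ne0$. Then
\[
N(f,\Psi;B)\gg B^{s-2}/\log B.
\]
\end{lemma}

\begin{proof}
The vector $\ba$ lies in a hyperbolic plane. We may therefore choose coordinates $(u,v,\bw)$ in which $\ba=(1,0,\bm0)$ and $f=uv+g(\bw)$, where $g$ is an integral quadratic form in $s-2$ variables. For a prime $p$, the polynomial
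\[
\Psi_p(\bw):=\Psi(p,-g(\bw)/p,\bw)
\]
has degree at most $D:=2\deg\Psi$, and $\Psi_p(\bm0)\ne0$.

We claim that $g$ has at least $\frac12p^{s-3}$ nonzero zeros in $\FF_p^{s-2}$ for a set of primes of positive natural density. If $\rank g\le 1$, then $g$ vanishes on a hyperplane and this is clear. Otherwise $g$ has a nondegenerate binary orthogonal summand. This is a hyperbolic plane modulo $p$ for a set of primes of density at least $\frac12$, and for these primes there are at least $(p-1)p^{s-4}$ nonzero zeros.

Represent such a zero by $\bw_0\in[0,p)^{s-2}$. By Lemma~\ref{lem:SZ} there is $\bt\in\{0,\dots,D\}^{s-2}$ such that $\bw=\bw_0+p\bt$ satisfies $\Psi_p(\bw)\ne0$. Then $(p,-g(\bw)/p,\bw)$ is a primitive integer zero of $f$ of size $O(p)$ at which $\Psi\ne0$. Different pairs $(p,\bw_0)$ give different projective points. Summing over $cB<p\le 2cB$, for a small constant $c>0$, completes the proof.
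\end{proof}

\subsection{Balanced lattices}

Let $m\ge 2$ and let $\Lambda\subset\ZZ^m$ be a subgroup of finite index. For a subspace $W\subset\QQ^m$ of dimension $j$, put
\[
d_\Lambda(W):=\frac{\det(\Lambda\cap W)}{(\det\Lambda)^{j/m}},
\]
where $\det$ denotes Euclidean covolume and the zero lattice has determinant $1$. We have the standard inequality
\begin{equation}\label{eq:submodular}
d_\Lambda(W\cap W')\,d_\Lambda(W+W')\le d_\Lambda(W)\,d_\Lambda(W').
\end{equation}
See \cite[Lemma~5.6]{EMM}; the powers of $\det\Lambda$ on the two sides agree. The weights $j(m-j)$ in the next definition also come from \cite[\S5]{EMM}.

\begin{defin}
Let $K\ge1$. We call $\Lambda$ \emph{$K$-balanced} if $d_\Lambda(W)\ge K^{-j(m-j)}$ for all $j$ and all subspaces $W\subset\QQ^m$ of dimension $j$. In this case a subspace $W$ of dimension $j$ is \emph{critical} if $0<j<m$ and $d_\Lambda(W)<K^{1-j(m-j)}$.
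\end{defin}

The lattice $\ZZ^m$ is $K$-balanced, since all its sublattices have determinant at least $1$.

\begin{lemma}\label{lem:balanced}
Suppose that $\Lambda$ is $K$-balanced.
\begin{enumerate}[(i)]
\item There is at most one critical subspace of each dimension.
\item There is a basis $\bb_1,\dots,\bb_m$ of $\Lambda$ with $|\bb_i|\ll_m K^{m-1}(\det\Lambda)^{1/m}$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $W\ne W'$ are critical subspaces of dimension $j$. Then $W\cap W'$ and $W+W'$ have dimensions $j-i$ and $j+i$ for some $i\ge1$. Since
\[
(j-i)(m-j+i)+(j+i)(m-j-i)=2j(m-j)-2i^2,
\]
the left-hand side of \eqref{eq:submodular} is at least $K^{2-2j(m-j)}$. The right-hand side is strictly smaller than this. This contradiction proves (i).

Let $\lambda_1\le\dots\le\lambda_m$ be the successive minima of $\Lambda$, and let $W$ be spanned by independent lattice vectors of lengths $\lambda_1,\dots,\lambda_{m-1}$. Then
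\[
\lambda_1\cdots\lambda_{m-1}\ge\det(\Lambda\cap W)\ge K^{-(m-1)}(\det\Lambda)^{1-1/m}.
\]
Minkowski's second theorem gives $\lambda_1\cdots\lambda_m\ll_m\det\Lambda$, and so $\lambda_m\ll_m K^{m-1}(\det\Lambda)^{1/m}$. Every lattice of rank $m$ has a basis of vectors of length $O_m(\lambda_m)$, by \cite[Ch.~V, Lemma~8]{Cas}. This proves (ii).
\end{proof}

\section{Geometry of tangent hyperplane sections}\label{sec:geometry}

The \emph{vertex} of a rational form $G$ is the space of rational vectors $\bu$ such that $\partial_{\bu}G$ is identically zero. Since this is a linear condition on $\bu$, the hypersurface $G=0$ is a cone over $\Qbar$ exactly when the vertex is nonzero.

\subsection{Choosing the point of tangency}

The following result is a consequence of the unirationality theorems of Colliot-Th\'el\`ene and Salberger \cite[Proposition~1.3]{CTS} and Koll\'ar \cite{Kol}.

\begin{prop}\label{prop:dense}
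Let $n\ge4$ and let $X\subset\PP^{n-1}$ be a geometrically integral cubic hypersurface over $\QQ$ that is not a cone. If $X(\QQ)\ne\emptyset$, then $X(\QQ)$ is Zariski dense in $X$.
\end{prop}

In this subsection $F$ is an absolutely irreducible rational cubic form in $n$ variables. Let $\Phi$ be the symmetric trilinear form with $\Phi(\bx,\bx,\bx)=F(\bx)$, and let $H(\bx)$ be the matrix of the bilinear form $\Phi(\bx,\cdot,\cdot)$. Let $r$ be the largest rank of $H(\bx)$ at a zero $\bx\in\Qbar^n$ of $F$. Suppose that $\ba\in\QQ^n$ satisfies
\begin{equation}\label{eq:general}
F(\ba)=0,\qquad \nabla F(\ba)\ne\bm0,\qquad \rank H(\ba)=r,
\end{equation}
and let $T:=\{\bx\in\QQ^n:\Phi(\ba,\ba,\bx)=0\}$ be the tangent hyperplane at $\ba$.

\begin{lemma}\label{lem:hessian}
We have $h(F)\le r-1$. The restriction to $T$ of the quadratic form $\Phi(\ba,\bx,\bx)$ has rank $r-2$.
\end{lemma}

\begin{proof}
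Let $R=\ker H(\ba)$. Then $R\subset T$, and $\ba\notin R$ because $\nabla F(\ba)\ne\bm0$. We claim that
\begin{equation}\label{eq:davenport}
\Phi(T,R,R)=0.
\end{equation}
This is a case of an identity of Davenport \cite{Dav}, in the geometric form given in \cite[Lemma~3.1]{BBGW}, and we recall the argument. We may assume that $r<n$. Choose coordinates in which
\[
H(\ba)=\begin{pmatrix}M&0\\0&0\end{pmatrix},
\]
with $M$ invertible of size $r$. For $i,j>r$, let $\Delta_{ij}(\bx)$ be the minor of $H(\bx)$ obtained by adjoining row $i$ and column $j$ to the leading $r\times r$ block. It vanishes at every zero of $F$, and so is divisible by $F$. Its derivative at $\ba$ in any direction $\bu\in T$ is therefore zero. This derivative equals $\det(M)H(\bu)_{ij}$, which proves \eqref{eq:davenport}.

In particular $F$ vanishes on $R$. For $\by\in R$ and $t\in\QQ$, every term of
\[
F(t\ba+\by)=t^3F(\ba)+3t^2\Phi(\ba,\ba,\by)+3t\Phi(\ba,\by,\by)+F(\by)
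\]
is now zero. So $F$ vanishes on $\QQ\ba\oplus R$, which has codimension $r-1$.

With respect to $\Phi(\ba,\cdot,\cdot)$, the space $T$ is the orthogonal complement of $\ba$. The orthogonal complement of $T$ is thus $\QQ\ba\oplus R$, which lies in $T$. The rank of the restriction to $T$ is therefore $(n-1)-(n-r+1)=r-2$.
\end{proof}

\begin{defin}
Let $Q$ and $C$ be rational quadratic and cubic forms in $\bz=(z_1,\dots,z_m)$. The cubic form
\[
G(x_0,\bz)=x_0Q(\bz)+C(\bz)
\]
is \emph{admissible} if $\rank Q\ge5$, $h(G)\ge5$, and the vertex of $G$ is zero.
\end{defin}

\begin{lemma}\label{lem:section}
Suppose that $h(F)\ge6$. Then there are an integer $m\le n-2$ and coordinates $(x_0,\bz,\by)\in\QQ\times\QQ^m\times\QQ^{n-2-m}$ on $T$ in which $\ba=(1,\bm0,\bm0)$ and $F|_T=G(x_0,\bz)$, with $G$ admissible.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:hessian}, the quadratic form $\partial_{\ba}(F|_T)=3\Phi(\ba,\bx,\bx)$ on $T$ has rank $r-2\ge h(F)-1\ge5$. In particular $\ba$ is not in the vertex of $F|_T$. Choose a basis of $T$ that begins with $\ba$ and ends with a basis of this vertex, and let $\by$ denote the coordinates along the vertex. Then $F|_T$ is a form $G(x_0,\bz)$ whose vertex is zero.

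Since $\Phi(\ba,\ba,T)=0$, we have $G=x_0Q(\bz)+C(\bz)$, where $Q=\partial_{\ba}(F|_T)$ has rank at least $5$. A subspace of codimension $c$ on which $G$ vanishes gives a subspace of $\QQ^n$ of codimension $c+1$ on which $F$ vanishes. Hence $h(G)\ge h(F)-1\ge5$.
\end{proof}

\subsection{The variety $Q=C=0$}

From here until the end of \S\ref{sec:node} we fix an admissible form $G=x_0Q+C$, scaled to have integer coefficients. Note that $m\ge5$.

\begin{lemma}\label{lem:prime}
The ideal $(Q,C)\subset\Qbar[\bz]$ is prime of height $2$.
\end{lemma}

\begin{proof}
Since $\rank Q\ge5$, the graded ring $\mathcal A=\Qbar[\bz]/(Q)$ is a unique factorisation domain, by the theorem of Klein and Nagata \cite[\S11]{Fos}. It suffices to show that $C$ is nonzero and irreducible in $\mathcal A$. Suppose not.

If $C=0$ in $\mathcal A$, put $S=\QQ^m$. Otherwise $C$ is a product of two or three homogeneous primes of $\mathcal A$, at least one of which is a linear form. The Galois group permutes the linear factors up to scalars, so their span is defined over $\QQ$. In this case let $S\subset\QQ^m$ be their common zero set.

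In both cases $S$ has codimension at most $3$, and $C|_S=\ell\cdot Q|_S$ for a linear form $\ell$ on $S$ with coefficients in $\Qbar$. This identity is a system of rational linear equations for the coefficients of $\ell$, so we may take $\ell$ to be rational. Then $G$ vanishes on
\[
\{(x_0,\bz):\bz\in S,\ x_0=-\ell(\bz)\},
\]
which has codimension at most $4$. This contradicts $h(G)\ge5$.
\end{proof}

For a prime $p$, let $V_p\subset\PP^{m-1}_{\FF_p}$ be defined by $Q=C=0$. We regard a point $\xi\in V_p(\FF_p)$ as a line in $\FF_p^m$. It is \emph{smooth} if $\nabla Q$ and $\nabla C$ are linearly independent at a generator $\bx$ of $\xi$. In this case
\[
T_\xi:=\{\bu\in\FF_p^m:\partial_{\bu}Q(\bx)=\partial_{\bu}C(\bx)=0\}
\]
has codimension $2$, and it contains $\xi$ by Euler's identity. A smooth point $\xi$ is \emph{transverse} to a subspace $E\subset\FF_p^m$ if
\[
\xi\not\subset E\qquad\text{and}\qquad E\not\subset T_\xi.
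\]

\begin{lemma}\label{lem:transverse}
There is $p_0$, depending only on $G$, with the following property. Let $p\ge p_0$ be prime, and let $\mathcal E$ be a collection of at most $m-1$ nonzero proper subspaces of $\FF_p^m$. Then at least $\frac12p^{m-3}$ smooth points of $V_p(\FF_p)$ are transverse to every $E\in\mathcal E$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:prime} and spreading out \cite[\S\S9.2 and 9.7]{EGA}, the ideal $I_p=(Q,C)\subset\overline{\FF}_p[\bz]$ is prime of height $2$ for all large $p$. The Lang--Weil estimate \cite{LW} gives
\[
\#V_p(\FF_p)=p^{m-3}+O(p^{m-7/2}).
\]
A form of degree at most $3$ that is not in $I_p$ cuts $V_p$ in dimension at most $m-4$ and degree at most $18$. It therefore vanishes at only $O_m(p^{m-4})$ points of $V_p(\FF_p)$. It suffices to find $O_m(1)$ such forms whose simultaneous nonvanishing implies smoothness and transversality.

Since $V_p$ is geometrically integral, it is generically smooth. So some $2\times2$ minor of the Jacobian matrix of $(Q,C)$ is not in $I_p$. This minor has degree $3$, and its nonvanishing implies smoothness.

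Let $E\in\mathcal E$. A nonzero linear form that vanishes on $E$ is not in $I_p$, and its nonvanishing at $\xi$ implies that $\xi\not\subset E$.

Finally, consider the linear map
\[
(c,\bu)\longmapsto(\partial_{\bu}Q,\ \partial_{\bu}C+cQ).
\]
Since $\partial_{(c,\bu)}G=x_0\partial_{\bu}Q+\partial_{\bu}C+cQ$, its kernel over $\QQ$ is the vertex of $G$, which is zero. The map is thus injective modulo all large $p$. The ideal $I_p$ contains no nonzero linear form, and its only quadratic forms are the multiples of $Q$. Hence, if we fix a nonzero $\bu\in E$, then one of $\partial_{\bu}Q$ and $\partial_{\bu}C$ is not in $I_p$. Its nonvanishing at $\xi$ implies that $\bu\notin T_\xi$.
\end{proof}

\section{Families of congruence lattices}\label{sec:lattices}

\subsection{A single prime}

Let $\xi\in V_p(\FF_p)$ be a smooth point. A bar will denote reduction modulo $p$. By Hensel's lemma we may fix $\bx_\xi\in\ZZ^m$ whose reduction generates $\xi$ and which satisfies $Q(\bx_\xi)\equiv C(\bx_\xi)\equiv0\bmod p^2$. Put
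\[
\Theta_\xi:=\{\bu\in\ZZ^m:\bar{\bu}\in T_\xi\},
\qquad
\Gamma_\xi:=\ZZ\bx_\xi+p\Theta_\xi.
\]

\begin{lemma}\label{lem:local}
The following hold.
\begin{enumerate}[(i)]
\item The image of $\Gamma_\xi$ in $\FF_p^m$ is $\xi$, and $\Gamma_\xi\cap p\ZZ^m=p\Theta_\xi$.
\item The lattice $\Gamma_\xi$ contains $p^2\ZZ^m$ and has determinant $p^{m+1}$.
\item If $\bz\in\Gamma_\xi$, then $Q(\bz)\equiv C(\bz)\equiv0\bmod p^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bz=t\bx_\xi+p\bu$, with $t\in\ZZ$ and $\bu\in\Theta_\xi$. Its reduction is $t\bar{\bx}_\xi$, which vanishes exactly when $p\mid t$. In that case $\bz\in p\Theta_\xi$, because $\bx_\xi\in\Theta_\xi$. This proves (i), and shows that $p\Theta_\xi$ has index $p$ in $\Gamma_\xi$. Since $\Theta_\xi$ contains $p\ZZ^m$ and has determinant $p^2$, we obtain (ii). Finally,
\[
C(\bz)\equiv t^3C(\bx_\xi)+pt^2\partial_{\bu}C(\bx_\xi)\equiv0\bmod p^2,
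\]
and the same expansion applies to $Q$.
\end{proof}

The next lemma is the main step. Its point is that the constant $K$ does not deteriorate.

\begin{lemma}\label{lem:step}
Let $p\ge p_0$ be prime and let $K\ge p^m$. Let $\Lambda\subset\ZZ^m$ be a $K$-balanced lattice of index prime to $p$. Then $\Lambda\cap\Gamma_\xi$ is $K$-balanced for at least $\frac12p^{m-3}$ smooth points $\xi\in V_p(\FF_p)$.
\end{lemma}

\begin{proof}
Let $W\subset\QQ^m$ be a subspace of dimension $j$, and let $\overline W$ be the image of $\Lambda\cap W$ in $\FF_p^m$. As the index of $\Lambda$ is prime to $p$, we have $\Lambda\cap p\ZZ^m=p\Lambda$, and hence
\begin{equation}\label{eq:saturated}
\Lambda\cap W\cap p\ZZ^m=p(\Lambda\cap W).
\end{equation}
In particular $\dim\overline W=j$. By Lemmas~\ref{lem:balanced}(i) and~\ref{lem:transverse}, at least $\frac12p^{m-3}$ smooth points $\xi$ are transverse to $\overline W$ for every critical subspace $W$ of $\Lambda$. Fix such a point and put $\Lambda'=\Lambda\cap\Gamma_\xi$.

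The indices of $\Lambda$ and $\Gamma_\xi$ are coprime, so $\det\Lambda'=p^{m+1}\det\Lambda$. Therefore
\begin{equation}\label{eq:ratio}
d_{\Lambda'}(W)=[\Lambda\cap W:\Lambda'\cap W]\,p^{-j-j/m}\,d_\Lambda(W).
\end{equation}
We must show that $d_{\Lambda'}(W)\ge K^{-j(m-j)}$. This is trivial for $j\in\{0,m\}$, so suppose that $0<j<m$.

If $W$ is not critical, then $j+j/m<m$ and \eqref{eq:ratio} give
\[
d_{\Lambda'}(W)\ge p^{-m}K^{1-j(m-j)}\ge K^{-j(m-j)}.
\]

Suppose that $W$ is critical. Any vector of $\Lambda'\cap W$ reduces to an element of $\xi\cap\overline W$, which is zero because $\xi\not\subset\overline W$. By \eqref{eq:saturated} and Lemma~\ref{lem:local}(i), it follows that
\[
\Lambda'\cap W=p\,\{\bu\in\Lambda\cap W:\bar{\bu}\in T_\xi\}.
\]
Since $\overline W\not\subset T_\xi$, this has index at least $p^{j+1}$ in $\Lambda\cap W$. Now \eqref{eq:ratio} gives
\[
d_{\Lambda'}(W)\ge p^{1-j/m}d_\Lambda(W)\ge K^{-j(m-j)}.\qedhere
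\]
\end{proof}

\subsection{Products of primes}

Fix an integer $k\ge1$, and let $L$ be sufficiently large in terms of $G$ and $k$. A \emph{datum} consists of primes $L<p_1<\dots<p_k\le2L$ together with smooth points $\xi_i\in V_{p_i}(\FF_{p_i})$ for $1\le i\le k$. To a datum we attach
\[
q:=p_1\cdots p_k,\qquad \Lambda:=\Gamma_{\xi_1}\cap\dots\cap\Gamma_{\xi_k}.
\]
Put
\[
Z:=L^{k(1+1/m)+m(m-1)}.
\]

\begin{prop}\label{prop:many}
There are $\gg_k L^{k(m-2)}(\log L)^{-k}$ data for which $\Lambda$ has a basis of vectors of size $O_k(Z)$.
\end{prop}

\begin{proof}
There are $\gg_k(L/\log L)^k$ choices for the primes. Fix one, and put $K=(2L)^m$. Starting from $\ZZ^m$, apply Lemma~\ref{lem:step} at $p_1,\dots,p_k$ in turn. This gives at least $(\frac12L^{m-3})^k$ choices of $(\xi_1,\dots,\xi_k)$ for which $\Lambda$ is $K$-balanced. Since $\det\Lambda=q^{m+1}$, Lemma~\ref{lem:balanced}(ii) provides a basis of vectors of size $\ll K^{m-1}q^{1+1/m}\ll_k Z$.
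\end{proof}

\section{Counting rational points}\label{sec:count}

\subsection{Cubics with a double point}\label{sec:node}

\begin{prop}\label{prop:node}
Let $G=x_0Q+C$ be an admissible form in $m+1$ variables, and let $\Psi(x_0,\bz)$ be a rational form not divisible by $G$. Then for every $\ve>0$,
\[
N(G,\Psi;B)\gg B^{m-5+15/(m+3)-\ve}.
\]
\end{prop}

\begin{proof}
Put $\varphi(\bz):=(-C(\bz),Q(\bz)\bz)$, so that $G(\varphi(\bz))=0$ identically, and let
\[
\Omega(\bz):=Q(\bz)\Psi(\varphi(\bz)).
\]
We first check that $\Omega$ is not the zero polynomial. The form $G$ is absolutely irreducible, since $Q$ and $C$ are coprime by Lemma~\ref{lem:prime}. It divides neither $Q$ nor $\Psi$, so it has a zero $(x_0,\bz)$ over $\Qbar$ at which $Q\Psi\ne0$. At this zero we have $\varphi(\bz)=Q(\bz)\cdot(x_0,\bz)$, and so $\Omega(\bz)\ne0$.

Fix $k\ge1$. Take one of the data given by Proposition~\ref{prop:many}, and let $\bb_1,\dots,\bb_m$ be a basis of $\Lambda$ of size $O_k(Z)$. Put $A=k+\deg\Omega+1$, assume that $L>A$, and consider the vectors
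\[
\bz=t_1\bb_1+\dots+t_m\bb_m,\qquad \bt\in\{1,\dots,A\}^m.
\]
By Lemma~\ref{lem:SZ}, at most $(\deg\Omega)A^{m-1}$ of them are zeros of $\Omega$. By Lemma~\ref{lem:local}(ii), the lattice $\Lambda$ contains $(q/p_i)^2\bx_{\xi_i}$, which is nonzero modulo $p_i$. So some coordinate of $\bz$ is a nonzero linear form in $\bt$ modulo $p_i$, and Lemma~\ref{lem:SZ} shows that $p_i\mid\bz$ for at most $A^{m-1}$ values of $\bt$. We may therefore choose $\bz\in\Lambda$ with
\begin{equation}\label{eq:z}
|\bz|\ll_k Z,\qquad \Omega(\bz)\ne0,\qquad p_i\nmid\bz\quad(1\le i\le k).
\end{equation}

By Lemma~\ref{lem:local}(iii), the vector $q^{-2}\varphi(\bz)$ has integer coordinates. It is nonzero, and defines a rational point with $G=0$ and $\Psi\ne0$ whose height is
\[
\ll_k Z^3/q^2\le L^\kappa,\qquad\text{where }\kappa:=k(1+3/m)+3m(m-1).
\]

We claim that each rational point arises in this way from only $O_k(1)$ data. Since $Q(\bz)\ne0$, the point determines the line spanned by $\bz$. Let $\bz_0$ be a primitive integer vector on this line. By \eqref{eq:z} we have $\bz=t\bz_0$ for an integer $t$ coprime to $q$. Hence every $p_i$ divides $Q(\bz_0)$. This is a nonzero integer of size $O_k(Z^2)$, so it has only $O_k(1)$ prime factors greater than $L$. There are thus $O_k(1)$ possibilities for $p_1,\dots,p_k$. Once these are known, Lemma~\ref{lem:local}(i) shows that $\xi_i$ is the line spanned by $\bz_0$ modulo $p_i$. This proves the claim.

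Take $L=cB^{1/\kappa}$, where $c>0$ is sufficiently small in terms of $G$, $\Psi$ and $k$. Proposition~\ref{prop:many} now gives
\[
N(G,\Psi;B)\gg_k B^{k(m-2)/\kappa}(\log B)^{-k}.
\]
As $k\to\infty$, the exponent $k(m-2)/\kappa$ tends to the quantity in \eqref{eq:exponent}. The result follows on choosing $k$ large in terms of $m$ and $\ve$.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem~\ref{thm:open}]
Choose a rational form $\Psi$, not divisible by $F$, that vanishes on $X\setminus U$. Then $N(U,B)\ge N(F,\Psi;B)$.

Suppose first that $h(F)\le5$. Let $S\subset\QQ^n$ be a subspace of dimension $n-5$ on which $F$ vanishes, and fix a nonzero $\bu\in S$. Since $X$ is not a cone, the quadratic form $\partial_{\bu}F$ is nonzero, and so it does not vanish identically on $X$. By Proposition~\ref{prop:dense}, there is a rational zero $\ba\notin S$ of $F$ with $\Psi(\ba)\ne0$ and $\partial_{\bu}F(\ba)\ne0$. For $\bx\in S$ we can write
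\[
F(\bx+t\ba)=tf(\bx,t),
\]
where $f$ is a quadratic form on the space $S\oplus\QQ\ba$ of dimension $n-4\ge4$. We have $f(\bm0,1)=0$ and $\partial_{\bu}f(\bm0,1)=\partial_{\bu}F(\ba)\ne0$. Lemma~\ref{lem:quadric} therefore gives
\[
N(U,B)\gg B^{n-6}/\log B,
\]
which suffices because $\delta_n\le1$.

Suppose now that $h(F)\ge6$. The conditions \eqref{eq:general} and $\Psi(\ba)\ne0$ define a nonempty open subset of $X$. By Proposition~\ref{prop:dense} they hold for some $\ba\in\QQ^n$. Take the coordinates $(x_0,\bz,\by)$ on $T$ and the admissible form $G$ from Lemma~\ref{lem:section}, and put $\Psi_0(x_0,\bz)=\Psi(x_0,\bz,\bm0)$. At $(1,\bm0)$ the form $G$ vanishes and $\Psi_0$ does not, so $G\nmid\Psi_0$.

Let $(x_0,\bz)$ be a primitive integer vector representing a point counted by $N(G,\Psi_0;B)$. Then $\Psi(x_0,\bz,\by)$ is a nonzero polynomial in $\by$. By Lemma~\ref{lem:SZ}, it is nonzero at $\gg B^{n-2-m}$ integer vectors with $|\by|\le B$. The resulting points of $U$ are all distinct and have height $O(B)$. Proposition~\ref{prop:node} thus gives
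\[
N(U,B)\gg B^{n-2-m}\cdot B^{m-5+15/(m+3)-\ve}\ge B^{n-7+15/(n+1)-\ve},
\]
since $m\le n-2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor} and Theorem~\ref{thm:wooley}]
After a rational change of variables we have $F=F_0(x_1,\dots,x_s)$, where $s\le n$ and the vertex of $F_0$ is zero.

Suppose that $F_0$ has no nontrivial rational zero. Then the rational zeros of $F$ are exactly the elements of its vertex, which has dimension $n-s$. By \cite[Theorem~1.1]{BBGW}, every rational cubic form in at least ten variables has a nontrivial rational zero, so $s\le9$. This is the second alternative of Corollary~\ref{cor}, and it gives $N_F(B)\gg B^{n-9}$.

Suppose instead that $F_0$ has a nontrivial rational zero. If $h(F_0)\le7$, then $F$ vanishes on a rational subspace of dimension $n-7\ge3$, whence $N(X,B)\gg B^{n-7}$. If $h(F_0)\ge8$, then $s\ge8$. Moreover $F_0$ is absolutely irreducible, since otherwise it would vanish on the common zero set of its linear factors, which is a rational subspace of codimension at most $3$. By Theorem~\ref{thm:open}, the hypersurface $F_0=0$ in $\PP^{s-1}$ has $\gg B^{s-7}$ rational points of height at most $B$. Adjoining arbitrary integer coordinates $x_{s+1},\dots,x_n\in[-B,B]$ again gives $N(X,B)\gg B^{n-7}$. This is the first alternative of Corollary~\ref{cor}, and Theorem~\ref{thm:wooley} follows because $N_F(B)\ge N(X,B)$.
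\end{proof}

\end{document}
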